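\documentclass{amsart}

\usepackage{amssymb,amsfonts}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\FK}{\widehat{\one_K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\as}{\operatorname{as}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dint}{\,\mathrm{d}}
\newcommand{\e}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{standing}{Standing Assumptions}
\numberwithin{equation}{section}

\title[The lattice point problem for arbitrary convex bodies]{The lattice point problem for arbitrary convex bodies \\ and random lattices}
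\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the size of the error term in the lattice point problem for an arbitrary convex body $K \subset \R^n$ and a random affine lattice. Let $v_K(s)$ be the volume of the union of all caps of $K$ of volume at most $s$. We prove that the error exceeds $s$ with probability comparable to $\min\{1, v_K(s)/s^2\}$. This holds for every $K$ of volume at least one and every $s$ up to a fixed fraction of that volume, with constants that depend only on $n$. In particular, the error for a dilate $RK$ has Hardy's order $R^{(n-1)/2}$ in probability if and only if $K$ has positive affine surface area. The same formula governs the visits of a random translation of a Haar-random torus to any convex body; in this model, it answers a question of Dolgopyat and Fayad on large deviations up to constant factors. We also find the optimal almost sure error exponent for truncations of any unbounded convex set. The main step is a two-sided estimate for the distribution function of the Fourier transform of a convex body.
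\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro}

Let $K$ be a convex body in $\R^n$, where $n \geq 2$, and let $\Gamma$ be a translate of a lattice of covolume one. The lattice point problem, which goes back to Gauss, asks for the size of
\begin{equation}\label{disc}
\Delta(K) = \Delta(K,\Gamma) := \#(\Gamma \cap K) - m(K),
\end{equation}
where $m$ is Lebesgue measure. For a disc of radius $R$, Hardy conjectured the bound $O(R^{1/2+\e})$. For a ball of radius $R$ in $\R^n$, G\"otze \cite{Go} conjectured the bound $O(R^{(n-1)/2+\e})$ for almost every lattice. Since the work of Kendall \cite{Ken}, much attention has been paid to the distribution of \eqref{disc} when $\Gamma$ is \textit{random}; a recent survey is \cite{Schl}. If $\Gamma$ is chosen according to Haar measure, then the variance of $\Delta(K)$ equals $m(K)$. Second moment estimates of this kind underlie Schmidt's almost sure bound $O\big(m(K)^{1/2+\e}\big)$ for increasing families of sets \cite{Schm}. The variance, however, is dominated by rare lattices. The \textit{typical} error is much smaller, and it depends on the shape of $K$.

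This dependence is well understood for two classes of bodies. For dilates $RK$ of a smooth body of positive curvature, the typical error has order $R^{(n-1)/2}$: see \cite{Ken, Ho, Kel}. For dilates of a polytope it is polylogarithmic, by a theorem of Skriganov \cite{Sk}, and for parallelograms Trevisan \cite{Tr} obtained a Cauchy limit law. The same two classes occur in the following theorem of Dolgopyat--Fayad, which concerns lattice points in long cylinders.

\begin{thm}[{\cite{DF1, DF2}}]\label{DF}
Let $d \geq 2$, let $\alpha$ and $y$ be independent and uniformly distributed in $\R^d/\Z^d$, and for $\Omega \subset \R^d/\Z^d$ set $D_N := \#\{0 \leq j < N : y + j\alpha \in \Omega\} - N m(\Omega)$.
\begin{itemize}
\item[(i)] If $\Omega = r\Omega_0$, where $\Omega_0$ is a convex body with analytic boundary of positive curvature and $r$ is uniformly distributed in a suitable interval, then $D_N / \big(r^{(d-1)/2} N^{(d-1)/(2d)}\big)$ has a limiting distribution.
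\item[(ii)] If $\Omega$ is a box with random side lengths, deformed by a random matrix near the identity, then $D_N/(\log N)^d$ has a limiting Cauchy distribution.
\end{itemize}
\end{thm}

\noindent In \cite[\S 3.2]{DF3}, Dolgopyat and Fayad ask about the normalization of $D_N$ for other sets $\Omega$ on a random torus, and about the probability of deviations that exceed this normalization. For dilates of a general convex body, the average decay estimate of Brandolini--Hofmann--Iosevich \cite{BHI} shows that $\Delta(RK) = O(R^{(n-1)/2})$ in probability. To our knowledge, the true order of the error for a general convex body has not been found, and neither has a geometric quantity that controls it. In this paper we supply that quantity and show that it describes typical values and large deviations alike.

\smallskip

We first fix our conventions. A \textsl{convex body} is a compact convex set with nonempty interior; no smoothness or symmetry is assumed. The constants implicit in $\ll$, $\gg$, and $\asymp$ depend only on the dimension, except as indicated by subscripts. We write $e(t) := e^{2\pi i t}$ and $\widehat f(\xi) := \int f(x)\, e(-\xi \cdot x) \dint x$. The dual of a lattice $\Lambda$ is denoted by $\Lambda^*$, and the set of nonzero points of $\Lambda$ by $\Lambda_{\neq 0}$.

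\begin{defn}\label{models}
A \textsl{Haar lattice} in $\R^n$ is a random lattice whose law is the invariant probability measure on $\operatorname{SL}_n(\R)/\operatorname{SL}_n(\Z)$. If $\Lambda$ is any random lattice of covolume one, a \textsl{uniform translate} of $\Lambda$ is a set $\Lambda + x$, where the conditional law of $x$ given $\Lambda$ is uniform on $\R^n/\Lambda$. A \textsl{Haar grid} is a uniform translate of a Haar lattice.
\end{defn}

\begin{defn}\label{wet}
Let $K \subset \R^n$ be a convex body.
\begin{itemize}
\item The \textsl{depth} of a point $x \in K$ is
$\delta_K(x) := \inf\{ m(K \cap H) : H \text{ is a closed half-space and } x \in H\}$.
\item For $s > 0$, we set $v_K(s) := m\big(\{x \in K : \delta_K(x) \leq s\}\big)$. This is the volume of the \textsl{wet part} of $K$, that is, of the complement in $K$ of the floating body.
\item The \textsl{critical level} of $K$ is $\sigma(K) := \sup\{ s > 0 : v_K(s) \geq s^2\}$.
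\item The \textsl{affine surface area} $\as(K)$ is the integral over $\partial K$ of the $(n+1)$-st root of the Gauss curvature, which exists almost everywhere.
\end{itemize}
\end{defn}

Here is our main result. A more general form of it is proved in \S \ref{gen}.

\begin{thm}\label{main}
There exists $\kappa = \kappa(n) \in (0, 1/2)$ with the following property. Let $K \subset \R^n$ be any convex body with $m(K) \geq 1$, and let $\Gamma$ be a Haar grid. Then
\begin{equation}\label{tail}
\PP\big( |\Delta(K)| > s \big) \asymp \min\left\{ 1, \frac{v_K(s)}{s^2} \right\} \qquad \text{whenever } 0 < s \leq \kappa\, m(K).
\end{equation}
In particular, $\sigma(K)$ is the typical size of the error:
\begin{equation}\label{typical}
\PP\big( |\Delta(K)| > \kappa\, \sigma(K) \big) \gg 1, \qquad \text{and} \qquad \PP\big( |\Delta(K)| > \lambda\, \sigma(K) \big) \ll \lambda^{-1} \quad \text{for every } \lambda \geq 1.
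\end{equation}
\end{thm}

\begin{rmk}\label{linear}
The constants in \eqref{tail} do not depend on $K$, so the theorem applies to families of bodies whose shapes vary in any manner. When $n \geq 3$, the upper bound in \eqref{tail} also holds for a Haar lattice in place of a Haar grid, wherever $K$ is located: see Theorem \ref{latticeupper}.
\end{rmk}

The function $v_K$ has been studied extensively in convex geometry, and each estimate for it now yields an estimate for lattice points.

\begin{cor}\label{dilates}
Let $K \subset \R^n$ be a convex body, let $\Gamma$ be a Haar grid, and let $R>0$ satisfy $m(RK) \geq 1$.
\begin{itemize}
\item[(i)] If $\as(K) > 0$, then
\[ \PP\big(|\Delta(RK)| > \lambda R^{(n-1)/2}\big) \asymp_K \lambda^{-2n/(n+1)} \qquad \text{for } 1 \leq \lambda \leq \kappa\, m(K) R^{(n+1)/2}. \]
If $\as(K) = 0$, then $R^{-(n-1)/2}\Delta(RK) \to 0$ in probability as $R \to \infty$.
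\item[(ii)] If $K$ is a polytope, then
\[ \PP\big(|\Delta(RK)| > s\big) \asymp_K \min\left\{1, \frac1s \log^{n-1}\frac{m(RK)}{s}\right\} \qquad \text{for } 0 < s \leq \kappa\, m(RK). \]
\item[(iii)] These cases are extremal: if $m(K) \geq 2$, then $\log^{n-1} m(K) \ll \sigma(K) \ll m(K)^{(n-1)/(2n)}$.
\end{itemize}
\end{cor}

Our next result treats toral translations. For a Haar-distributed torus and every convex body, it gives the order of both the normalization and the large deviation probabilities that are asked for in \cite{DF3}.

\begin{thm}\label{toral}
Let $d \geq 2$, let $L$ be a Haar lattice in $\R^d$, and, given $L$, let $\alpha$ and $y$ be independent and uniformly distributed in $\R^d/L$. Let $\Omega \subset \R^d$ be any convex body, let $N \in \N$ satisfy $N m(\Omega) \geq 1$, and set
\[ D_N := \sum_{j=0}^{N-1} \#\big( (L + y + j\alpha) \cap \Omega \big) - N m(\Omega). \]
Then for $m(\Omega) \leq s \leq \kappa(d+1)\, N m(\Omega)$ we have
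\begin{equation}\label{toraltail}
\PP\big(|D_N| > s\big) \asymp \min\left\{ 1, \frac{1}{s^2} \int_0^N v_\Omega\Big(\frac st\Big) \dint t \right\}.
\end{equation}
Up to constants depending on $\Omega$, the right-hand side equals
\[ \begin{cases}
\min\big\{1, \big(N^{(d-1)/(2d)}/s\big)^{2d/(d+1)}\big\} & \text{if } \as(\Omega) > 0, \\[2pt]
\min\big\{1, s^{-1}\log^d\big(N m(\Omega)/s\big)\big\} & \text{if } \Omega \text{ is a polytope.}
\end{cases} \]
\end{thm}

We are also able to control a continuous family of bodies almost surely, provided that the family is cut from one convex set by parallel hyperplanes.

\begin{thm}\label{almostsure}
Let $C \subset \R^n$ be an unbounded closed convex set with nonempty interior, and let $\ell$ be a linear form such that $C_R := \{x \in C : \ell(x) \leq R\}$ is compact for every $R$. Set
\[ \beta(C) := \limsup_{R \to \infty} \frac{\log \sigma(C_R)}{\log R}. \]
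\begin{itemize}
\item[(i)] Let $\Gamma$ be a Haar grid or, if $n \geq 3$, a Haar lattice. Then almost surely $\Delta(C_R) = O\big(R^{\beta(C) + \e}\big)$ as $R \to \infty$, for every $\e > 0$.
\item[(ii)] For a Haar grid, statement {\rm (i)} is false with any smaller number in place of $\beta(C)$.
\item[(iii)] If $n \geq 3$ and $C$ is the cone over a convex body $\Omega \subset \R^{n-1}$ with $\as(\Omega) > 0$, truncated parallel to its base, then $\beta(C) = \frac{n(n-2)}{2(n-1)}$.
\end{itemize}
\end{thm}

\begin{rmk}
For a circular cone in $\R^3$, the optimal exponent is thus $3/4$, whereas Schmidt's theorem gives $3/2$. For the paraboloid $x_n \geq x_1^2 + \dots + x_{n-1}^2$, the bodies $C_R$ are affine images of one body of positive affine surface area, and one obtains $O\big(m(C_R)^{(n-1)/(2n) + \e}\big)$. This is the exponent of Hardy and G\"otze. We do not prove their conjectures: concentric balls are not truncations of a single convex set, and Theorem \ref{main} concerns one radius at a time.
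\end{rmk}

All of these results rest on the following theorem, in which no lattice appears.

\begin{thm}\label{simplefourier}
For every convex body $K \subset \R^n$ and every $s$ with $0 < s \leq 2\kappa\, m(K)$, we have
\[ m\big(\{ \xi \in \R^n : |\FK(\xi)| > s \}\big) \asymp \frac{v_K(s)}{s^2}. \]
\end{thm}

\begin{rmk}\label{pointwise}
It is a familiar principle that $|\FK(\xi)|$ is bounded by the volumes of the two caps of width $1/|\xi|$ that are orthogonal to $\xi$. This was proved by Podkorytov \cite{Po} in the plane and by Bruna--Nagel--Wainger \cite{BNW} for smooth bodies of finite type; see \cite{BT, Be, BCT} for refinements and applications to discrepancy. For general bodies the principle is false. For example, the Fourier transform of a double cone in $\R^3$ decays like $|\xi|^{-2}$ along the axis, while the caps have volume of order $|\xi|^{-3}$. Theorem \ref{simplefourier} shows that caps nevertheless determine the \textit{distribution} of $|\FK|$ in every dimension.
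\end{rmk}

\begin{rmk}
Several of our tools are borrowed. The separation of a few resonant frequencies from a remainder that is small in $L^2$ is as in \cite{DF1, DF2}. Coverings by Macbeath regions are due to Ewald--Larman--Rogers \cite{ELR} and B\'ar\'any--Larman \cite{BL}, and B\'ar\'any--Matou\v{s}ek \cite{BM} related the wet part to the convex hull of the points of a randomly placed lattice. The change of variables by the gradient of the logarithmic Laplace transform comes from Klartag \cite{Kl}; for its relation to depth and to wet parts, see \cite{BC, GP}. We isolate the probabilistic input as axioms of Siegel and Rogers type, adapting the terminology of Kleinbock--Skenderi \cite{KS}.
\end{rmk}

\section{General results}\label{gen}

Throughout this section, $K \subset \R^n$ is a convex body. We abbreviate
\[ V := m(K), \qquad \delta := \delta_K, \qquad v := v_K, \qquad q(s) := \frac{v(s)}{s^2}, \qquad G(s) := m\big(\{\xi : |\FK(\xi)| > s\}\big). \]
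Let $h(\xi) := \max_{x \in K} \xi \cdot x$, and define
\[ \omega(\xi) := \int_K e^{\xi \cdot x - h(\xi)} \dint x, \qquad p_\xi(x) := \frac{e^{\xi \cdot x - h(\xi)}}{\omega(\xi)}\, \one_K(x), \qquad b(\xi) := \int x\, p_\xi(x) \dint x. \]
Thus $\omega(\xi)$ is a smoothed volume of the cap of width $1/|\xi|$ with outer normal $\xi$. The function $p_\xi$ is a log-concave probability density with maximum $1/\omega(\xi)$ and barycenter $b(\xi)$. For $x \in \inte K$, set
\[ B_x := (K - x) \cap (x - K). \]
This is a symmetric convex body, and $x + B_x \subseteq K$ is the Macbeath region of $x$. We recall some standard facts.

\begin{thm}[{\cite[\S 5]{LV}, \cite[\S 3]{Kl}, \cite[\S 3]{BE}}]\label{logconcave}
Let $p$ be a log-concave probability density on $\R^n$ with barycenter $b$ and covariance matrix $\Cov(p)$.
\begin{itemize}
\item[(i)] We have $\int_H p \geq 1/e$ for every closed half-space $H$ that contains $b$.
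\item[(ii)] We have $\det \Cov(p) \asymp (\sup p)^{-2}$, and the support of $p$ contains an ellipsoid centered at $b$ of volume $\gg (\sup p)^{-1}$.
\item[(iii)] The map $\xi \mapsto b(\xi)$ is a diffeomorphism of $\R^n$ onto $\inte K$, and its differential at $\xi$ is $\Cov(p_\xi)$.
\end{itemize}
\end{thm}

\begin{lem}\label{depth}
Let $\xi \in \R^n$. Then the following hold.
\begin{itemize}
\item[(i)] The function $t \mapsto t^n \omega(t\xi)$ is nondecreasing on $(0,\infty)$.
\item[(ii)] We have $e^{-1}\omega(\xi) \leq \delta\big(b(\xi)\big) \leq e^n \omega(\xi)$.
\item[(iii)] We have $m(B_x) \asymp \delta(x)$ for every $x \in \inte K$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Choose $x_0 \in K$ with $\xi \cdot x_0 = h(\xi)$. Then $t^n\omega(t\xi) = \int_{t(K - x_0)} e^{\xi \cdot y} \dint y$, and the domain of integration grows with $t$.

(ii) If a closed half-space $H$ contains $b(\xi)$, then $1/e \leq \int_H p_\xi \leq m(K \cap H)/\omega(\xi)$. This gives the first inequality. The second is trivial for $\xi = 0$, so let $\xi \neq 0$. The logarithmic derivative at $t = 1$ of the function in (i) is $n + \xi \cdot b(\xi) - h(\xi)$, and it is nonnegative. Hence $b(\xi)$ lies in the half-space $\{x : \xi \cdot x \geq h(\xi) - n\}$, whose intersection with $K$ has volume at most $e^n\omega(\xi)$.

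(iii) A half-space that contains $x$ contains at least half of the volume of $x + B_x$, so $m(B_x) \leq 2\delta(x)$. Conversely, write $x = b(\xi)$. By Theorem \ref{logconcave}(ii), the body $K$ contains an ellipsoid centered at $x$ of volume $\gg \omega(\xi) \gg \delta(x)$. This ellipsoid lies in $x + B_x$.
\end{proof}

The next lemma records the regularity of $v$ and expresses $v$ through the function
\[ W(s) := m\big(\{\xi \in \R^n : \omega(\xi) > s\}\big). \]

\begin{lem}\label{regular}
Let $s > 0$ and $\lambda \geq 1$. Then the following hold.
\begin{itemize}
\item[(i)] We have $v(\lambda s) \ll \lambda\, v(s)$. Consequently, $\lambda^{-2} q(s) \leq q(\lambda s) \ll \lambda^{-1} q(s)$.
\item[(ii)] If $\lambda s < V/e$, then $v(s) \leq n \lambda^{-1/n}\, v(\lambda s)$.
\item[(iii)] There exists $c_0 = c_0(n) \in (0,1)$ such that $W(s) \asymp q(s)$ whenever $s \leq c_0 V$.
\end{itemize}
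\end{lem}

\begin{proof}
Set $U(s) := \int_{\{\omega \leq s\}} \omega^2 \dint m$. By Theorem \ref{logconcave}, the Jacobian of $b$ is $\asymp \omega^2$. Changing variables and using Lemma \ref{depth}(ii), we obtain
\begin{equation}\label{Uv}
v(s/e) \ll U(s) \ll v(e^n s).
\end{equation}
We likewise obtain $\int \omega^2 \dint m \ll V$, so $W(s)$ is finite. If $\omega(\xi) > \lambda s$, then $\omega(\lambda^{1/n}\xi) > s$ by Lemma \ref{depth}(i). Therefore
\begin{equation}\label{Wscale}
W(\lambda s) \leq \lambda^{-1} W(s).
\end{equation}
In particular, the set $\{s < \omega \leq 2s\}$ has measure at least $W(s)/2$, whence
\begin{equation}\label{WU}
s^2 W(s) \leq 2\, U(2s).
\end{equation}

(i) By \eqref{Wscale} and \eqref{WU},
\[ U(\lambda s) \leq U(s) + \sum_{j \geq 0 \,:\, 2^j < \lambda} (2^{j+1}s)^2\, W(2^j s) \leq U(s) + 8\lambda s^2 W(s) \leq 17\lambda\, U(2s). \]
Replacing $(s, \lambda)$ by $(s/2, 2\lambda)$ gives $U(\lambda s) \leq 34 \lambda\, U(s)$. Together with \eqref{Uv}, this shows that
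\begin{equation}\label{Usame}
U(s) \asymp v(s) \qquad \text{for every } s > 0,
\end{equation}
and (i) follows.

(ii) For each unit vector $u$, the function $x \mapsto m(\{y \in K : u \cdot y \geq u \cdot x\})^{1/n}$ is concave on $K$ by the Brunn--Minkowski inequality. The infimum of these functions is $\delta^{1/n}$, which is therefore concave. Write $K_t := \{x \in K : \delta(x) > t\}$ and $\theta := \lambda^{-1/n}$. The set $K_{\lambda s}$ is nonempty because $\delta\big(b(0)\big) \geq V/e$, and concavity gives $(1 - \theta)K + \theta K_{\lambda s} \subseteq K_s$. A second application of the Brunn--Minkowski inequality yields
\[ \left(1 - \frac{v(s)}{V}\right)^{1/n} \geq 1 - \theta + \theta\left(1 - \frac{v(\lambda s)}{V}\right)^{1/n} \geq 1 - \theta\, \frac{v(\lambda s)}{V}. \]
Now raise both sides to the $n$-th power and use Bernoulli's inequality.

(iii) The upper bound follows from \eqref{WU}, \eqref{Usame}, and (i). By (ii) and \eqref{Usame}, there exists $\lambda_0 = \lambda_0(n) > 1$ such that $2U(s) \leq U(\lambda_0 s)$ whenever $\lambda_0 s < V/e$. Set $c_0 := 1/(3\lambda_0)$. For $s \leq c_0 V$ we then have
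\[ v(s) \ll U(s) \leq U(\lambda_0 s) - U(s) \leq \lambda_0^2 s^2\, W(s). \qedhere \]
\end{proof}

\begin{rmk}\label{sigma}
Since $v(V) = V$, Lemma \ref{regular}(i) gives $v(s) \gg s$ for $s \leq V$. As $v \leq V$, it follows that $\sigma := \sigma(K)$ satisfies $0 < \sigma \leq V^{1/2}$. The monotonicity of $v$ implies $\sigma^2 \leq v(\sigma) \leq v(2\sigma) < 4\sigma^2$, so that $q(\sigma) \asymp 1$. If $V \geq 1$, then $\sigma \leq V$, and hence $\sigma^2 \gg v(\sigma) \gg \sigma$; that is, $\sigma \gg 1$.
\end{rmk}

We now split $\one_K$ into a part that lives on the wet part and a part whose Fourier transform is concentrated on a small set.

\begin{lem}\label{split}
For every $s > 0$, there exists a smooth function $f$ with $0 \leq f \leq \one_K$ such that $f$ and $g := \one_K - f$ satisfy
\[ \int g \dint m \ll v(s), \qquad \int |\widehat f|^{1/2} \dint m \ll \frac{v(s)}{s^{3/2}}, \qquad \int |\widehat f| \dint m \ll \frac{v(s)}{s} \log\left(2 + \frac Vs\right). \]
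\end{lem}

\begin{proof}
We first note that if $x \in \inte K$, $0 < \e < 1$, and $y \in x + \e B_x$, then
\begin{equation}\label{slow}
(1 - \e) B_x \subseteq B_y \subseteq (1 + \e) B_x.
\end{equation}
The first inclusion holds because $y \pm (1 - \e)B_x \subseteq x + B_x \subseteq K$. For the second, write $y = x + \e u$ with $u \in B_x$, and let $z \in B_y$. Then $x \pm z/(1 + \e) = \big((y \pm z) + \e(x - u)\big)/(1 + \e)$ belongs to $K$.

Choose a maximal family of points $x_i \in \inte K$ for which the sets $x_i + \frac1{20}B_{x_i}$ are pairwise disjoint. This family is countable. Write
\[ B_i := B_{x_i}, \qquad a_i := m(B_i), \qquad Q_i := x_i + \tfrac12 B_i \subset \inte K. \]
For each $x \in \inte K$, the set $x + \frac1{20}B_x$ meets some $x_i + \frac1{20}B_i$. By \eqref{slow} we then have $B_x \subseteq \frac{21}{19}B_i$, and hence $x \in x_i + \frac18 B_i$. So the sets $x_i + \frac18 B_i$ cover $\inte K$. If $Q_i$ meets $Q_j$, then \eqref{slow} gives
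\begin{equation}\label{neighbors}
\tfrac13 B_i \subseteq B_j \subseteq 3B_i.
\end{equation}
In this case $x_j + \frac1{20}B_j$ is a subset of $x_i + 3B_i$ of volume $\gg a_i$. By disjointness, each $Q_i$ meets only $O(1)$ of the $Q_j$.

Let $D$ be the Euclidean unit ball. By John's theorem, there are linear maps $A_i$ with $D \subseteq A_i^{-1}B_i \subseteq \sqrt n\, D$. Fix a smooth probability density $\eta$ supported in $\frac18 D$, and define $\psi_i$ by
\[ \psi_i(x_i + A_i z) := \big(\one_{\frac14 A_i^{-1}B_i} * \eta\big)(z). \]
Then $\psi_i$ equals $1$ on $x_i + \frac18 B_i$ and is supported in $x_i + \frac38 B_i$. The functions $\varphi_i := \psi_i / \sum_j \psi_j$ form a smooth partition of unity on $\inte K$. By \eqref{neighbors}, we have $\|A_j^{-1}A_i\| \leq 3\sqrt n$ whenever $Q_j$ meets $Q_i$. It follows that the function $z \mapsto \varphi_i(x_i + A_i z)$, which is supported in $\sqrt n\, D$, has derivatives of order at most $2n + 2$ that are $O(1)$. Since $|\det A_i| \asymp a_i$, integration by parts gives $|\widehat{\varphi_i}(\xi)| \ll a_i \big(1 + |A_i^{\mathsf T}\xi|\big)^{-2n-2}$. Hence
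\begin{equation}\label{bump}
\int |\widehat{\varphi_i}|^{1/2} \dint m \ll a_i^{-1/2} \qquad \text{and} \qquad \int |\widehat{\varphi_i}| \dint m \ll 1.
\end{equation}

By \eqref{slow} and Lemma \ref{depth}(iii), we have $\delta \asymp a_i$ on $Q_i$. Using the disjointness of the sets $x_i + \frac1{20}B_i$ and Lemma \ref{regular}(i), we infer that for each integer $k \geq 0$,
\begin{equation}\label{count}
\#\{ i : 2^k s < a_i \leq 2^{k+1} s \} \ll \frac{v(2^k s)}{2^k s} \ll \frac{v(s)}{s}.
\end{equation}
This set of indices is empty if $2^k s \geq V$. Now let $f$ be the finite sum $\sum_{a_i > s}\varphi_i$. Off the null set $\partial K$, the function $g$ is nonzero only at points where $\delta \ll s$. This and Lemma \ref{regular}(i) prove the first estimate. The other two follow upon summing \eqref{bump} with the help of \eqref{count} and the subadditivity of the square root.
\end{proof}

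We can now prove Theorem \ref{simplefourier} in a stronger form. With $c_0$ as in Lemma \ref{regular}(iii), we set
\[ \kappa := 2^{-4n-1} c_0. \]

\begin{thm}\label{fourier}
Let $K \subset \R^n$ be a convex body. Then the following hold.
\begin{itemize}
\item[(i)] For every $s > 0$, we have $\int \min\{|\FK|, s\}^2 \dint m \ll v(s)$. In particular, $G(s) \ll q(s)$.
\item[(ii)] For $0 < s \leq 2\kappa V$, we have $G(s) \gg q(s)$.
\end{itemize}
\end{thm}

\begin{proof}
(i) Let $f$ and $g$ be as in Lemma \ref{split}. Pointwise, we have
\[ \min\{|\FK|, s\}^2 \leq 2\min\{|\widehat f|, s\}^2 + 2|\widehat g|^2 \leq 2 s^{3/2}|\widehat f|^{1/2} + 2|\widehat g|^2. \]
Now integrate, using Plancherel's theorem and the inequality $g^2 \leq g$.

(ii) Set $s_1 := 2^{4n}s \leq c_0V$ and $r := 1/(4n)$. For each $\xi \in \R^n$, the entire function
\[ F(z) := \int_K e^{z(\xi \cdot x - h(\xi))} \dint x \]
is bounded on the half-plane $\operatorname{Re} z \geq 0$. It satisfies $F(1) = \omega(\xi)$ and $|F(it)| = |\FK(t\xi/2\pi)|$ for real $t$. The bounded subharmonic function $|F|^r$ is majorized by its Poisson integral, so
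\begin{equation}\label{poisson}
\omega(\xi)^r \leq \int_\R \left|\FK\Big(\frac{t\xi}{2\pi}\Big)\right|^r \frac{\mathrm{d}t}{\pi(1 + t^2)}.
\end{equation}
By Lemma \ref{regular}(iii), the set $\{\omega > s_1\}$ has measure $W(s_1) \asymp q(s_1)$. Let $\xi$ be uniformly distributed on this set, let $t$ be an independent standard Cauchy variable, and put
\[ Y := s_1^{-1}\left|\FK\Big(\frac{t\xi}{2\pi}\Big)\right|. \]
By \eqref{poisson}, we have $\EE Y^r \geq 1$. On the other hand, for any $y, \tau > 0$, conditioning on $t$ gives
\[ \PP(Y > y) \leq \PP(|t| \leq \tau) + \left(\frac{2\pi}{\tau}\right)^n \frac{G(ys_1)}{W(s_1)}. \]
The first term is at most $\tau$. Optimizing in $\tau$, we obtain
\begin{equation}\label{Ytail}
\PP(Y > y) \ll \left(\frac{G(ys_1)}{q(s_1)}\right)^{1/(n+1)}.
\end{equation}
For $y \geq 1$, part (i) and Lemma \ref{regular}(i) give $G(ys_1) \ll q(s_1)/y$, so that $\PP(Y > y) \ll y^{-1/(n+1)}$. Since $2r < 1/(n+1)$, it follows that $\EE Y^{2r} \ll 1$. By the Cauchy--Schwarz inequality,
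\[ \tfrac12 \leq \EE\big[Y^r \one_{\{Y^r > 1/2\}}\big] \ll \PP\big(Y > 2^{-4n}\big)^{1/2}. \]
We now apply \eqref{Ytail} with $y = 2^{-4n}$ and conclude that $G(s) \gg q(s_1) \gg q(s)$.
\end{proof}

We next state the two properties of a random lattice that convert Theorem \ref{fourier} into a result about lattice points.

\begin{defn}\label{axioms}
Let $\Lambda$ be a random lattice of covolume one in $\R^n$.
\begin{itemize}
\item[(i)] The pair $(\Lambda, K)$ is of \textsl{Siegel type} if for every Borel function $\phi : [0,\infty) \to [0,\infty)$ with $\phi(0) = 0$,
\[ \EE \sum_{w \in \Lambda^*_{\neq 0}} \phi\big(|\FK(w)|\big) = \int \phi\big(|\FK|\big) \dint m. \]
\item[(ii)] Let $s_0 \geq 0$ and $c > 0$. The pair $(\Lambda, K)$ is of \textsl{$(s_0, c)$-Rogers type} if for every $s > s_0$,
\[ \PP\Big( |\FK(w)| > s \text{ for some } w \in \Lambda^*_{\neq 0} \Big) \geq c \min\{1, G(s)\}. \]
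\end{itemize}
\end{defn}

\begin{thm}\label{general}
Suppose that $(\Lambda, K)$ is of Siegel type, and let $\Gamma$ be a uniform translate of $\Lambda$. Then the following hold.
\begin{itemize}
\item[(i)] For every $s > 0$, we have $\PP\big(|\Delta(K)| > s\big) \ll q(s)$.
\item[(ii)] Suppose also that $(\Lambda, K)$ is of $(s_0, c)$-Rogers type and that $V \geq 1$. Then for every $s > 0$ with $s_0 \leq s \leq \kappa V$, we have $\PP\big(|\Delta(K)| > s\big) \gg_c \min\{1, q(s)\}$.
\end{itemize}
\end{thm}

\begin{proof}
Write $\Delta := \Delta(K)$. For fixed $\Lambda$, the function $x \mapsto \Delta(K, \Lambda + x)$ on $\R^n/\Lambda$ has mean zero, and its Fourier coefficient at $w \in \Lambda^*_{\neq 0}$ is $\FK(w)$. Therefore
\begin{equation}\label{parseval}
T^2 := \EE\big[\Delta^2 \mid \Lambda\big] = \sum_{w \in \Lambda^*_{\neq 0}} |\FK(w)|^2 \qquad \text{and} \qquad \EE\big[|\Delta| \mid \Lambda\big] \geq M := \sup_{w \in \Lambda^*_{\neq 0}} |\FK(w)|.
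\end{equation}
The Siegel property and Theorem \ref{fourier}(i) show that for every $s > 0$,
\begin{equation}\label{Tbound}
\EE \min\left\{1, \frac{T^2}{s^2}\right\} \leq \frac1{s^2}\, \EE \sum_{w \in \Lambda^*_{\neq 0}} \min\{|\FK(w)|, s\}^2 \ll q(s).
\end{equation}

(i) By Chebyshev's inequality, $\PP\big(|\Delta| > s \mid \Lambda\big) \leq \min\{1, T^2/s^2\}$. Now use \eqref{Tbound}.

(ii) Let $j \geq 0$ be the least integer for which $q(2^j s) \leq 1$ or $2^j s > \kappa V/2$, and set $u := 2^j s$. Then $s \leq u \leq \kappa V$. Since $v \leq V$ and $V \geq 1$, we have $q(u) \leq 4\kappa^{-2}$. If $j \geq 1$, then $q(u) \geq q(u/2)/4 > 1/4$. In all cases,
\[ \min\{1, q(s)\} \ll q(u) \ll 1. \]
The Rogers property and Theorem \ref{fourier}(ii) now give $\PP(M > 2u) \gg c\, q(u)$. By \eqref{Tbound} and Lemma \ref{regular}(i), we have $\PP(T > \lambda u) \ll q(\lambda u) \ll q(u)/\lambda$ for every $\lambda \geq 1$. We may therefore fix $\lambda = \lambda(n,c)$ such that
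\begin{equation}\label{goodevent}
\PP\big(M > 2u \text{ and } T \leq \lambda u\big) \gg_c q(u).
\end{equation}
The event in \eqref{goodevent} depends only on $\Lambda$. On this event, \eqref{parseval} and the Cauchy--Schwarz inequality give
\[ u \leq \EE\big[|\Delta|\, \one_{\{|\Delta| > u\}} \mid \Lambda\big] \leq \lambda u\; \PP\big(|\Delta| > u \mid \Lambda\big)^{1/2}, \]
so that $\PP\big(|\Delta| > u \mid \Lambda\big) \geq \lambda^{-2}$. We conclude that
\[ \PP\big(|\Delta| > s\big) \geq \PP\big(|\Delta| > u\big) \gg_c q(u) \gg \min\{1, q(s)\}. \qedhere \]
\end{proof}

\section{Applications of general results}\label{app}

To verify the axioms, we use the mean value theorem of Siegel \cite{Si} and the variance bounds of Rogers \cite{Ro} and Schmidt \cite{Schm}.

\begin{thm}[{see \cite[Theorem 2.2]{KS}}]\label{SR}
Let $\Lambda$ be a Haar lattice in $\R^n$, where $n \geq 2$, and let $E \subset \R^n$ be a bounded Borel set.
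\begin{itemize}
\item[(i)] For every Borel function $\phi \geq 0$ on $\R^n$, we have $\EE\sum_{w \in \Lambda_{\neq 0}} \phi(w) = \int \phi \dint m$.
\item[(ii)] The number of primitive points of $\Lambda$ in $E$ has mean $m(E)/\zeta(n)$ and variance $\ll m(E)$.
\item[(iii)] If $n \geq 3$, then $\#(\Lambda_{\neq 0} \cap E)$ has variance $\ll m(E)$.
\end{itemize}
\end{thm}

\begin{rmk}\label{layer}
The dual of a Haar lattice is again a Haar lattice. Moreover, (ii) and (iii) extend to sums of any Borel function $\phi : \R^n \to [0,1]$ of bounded support, with $\int \phi \dint m$ in place of $m(E)$. To see this, write $\phi = \int_0^1 \one_{\{\phi > t\}} \dint t$. By Minkowski's inequality, the standard deviation of the sum is $\ll \int_0^1 m(\{\phi > t\})^{1/2} \dint t \leq \big(\int \phi \dint m\big)^{1/2}$.
\end{rmk}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Lambda$ be a Haar lattice. By Theorem \ref{SR}(i), the pair $(\Lambda, K)$ is of Siegel type. For $s > 0$, the set $E := \{|\FK| > s\}$ is bounded by the Riemann--Lebesgue lemma. Suppose that $m(E) > 0$, and let $Z$ be the number of primitive points of $\Lambda^*$ in $E$. By Theorem \ref{SR}(ii),
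\begin{equation}\label{secondmoment}
\PP(Z > 0) \geq \frac{(\EE Z)^2}{\EE Z^2} \gg \frac{m(E)^2}{m(E)^2 + m(E)} \gg \min\{1, m(E)\}.
\end{equation}
So the pair is of $(0, c)$-Rogers type for some $c = c(n)$, and Theorem \ref{general} gives \eqref{tail}. By Remark \ref{sigma}, we have $\sigma(K) \leq m(K)$ and $q\big(\sigma(K)\big) \asymp 1$. Hence \eqref{typical} follows from Theorem \ref{general} and Lemma \ref{regular}(i).
\end{proof}

The explicit estimates in \S \ref{intro} depend on the following known facts about wet parts.

\begin{thm}[{\cite{SW, BL}; see also \cite{Ba}}]\label{wetfacts}
Let $K \subset \R^n$ be a convex body of volume $V$.
\begin{itemize}
\item[(i)] As $s \to 0$, the ratio $v_K(s)/s^{2/(n+1)}$ tends to $c_n \as(K)$, where $c_n > 0$ depends only on $n$.
\item[(ii)] If $K$ is a polytope, then $v_K(s) \asymp_K s \log^{n-1}(V/s)$ for $0 < s \leq V/2$.
\item[(iii)] If $s/V$ is sufficiently small in terms of $n$, then $s\log^{n-1}(V/s) \ll v_K(s) \ll V (s/V)^{2/(n+1)}$.
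\end{itemize}
\end{thm}

\begin{proof}[Proof of Corollary \ref{dilates}]
For every invertible affine map $A$ that multiplies volumes by $J$, we have
\begin{equation}\label{affine}
v_{AK}(s) = J\, v_K(s/J).
\end{equation}
Hence, if $s = \lambda R^{(n-1)/2}$ and $u := \lambda R^{-(n+1)/2}$, then
\[ \frac{v_{RK}(s)}{s^2} = \lambda^{-2n/(n+1)}\, \frac{v_K(u)}{u^{2/(n+1)}}. \]
By Theorem \ref{wetfacts}(i), the last quotient is $\asymp_K 1$ for $0 < u \leq m(K)$ if $\as(K) > 0$, and it tends to $0$ with $u$ if $\as(K) = 0$. So (i) follows from Theorem \ref{main}. Statement (ii) follows in the same way from Theorem \ref{wetfacts}(ii).

For (iii), recall from Remark \ref{sigma} that $1 \ll \sigma(K) \leq m(K)^{1/2}$. This settles the case in which $m(K)$ is bounded. If $m(K)$ is large, then Theorem \ref{wetfacts}(iii) applies with $s = \sigma(K)$, and we use $v_K\big(\sigma(K)\big) \asymp \sigma(K)^2$.
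\end{proof}

We shall also need the wet parts of cylinders and cones.

\begin{lem}\label{cylcone}
Let $n \geq 3$, let $\Omega \subset \R^{n-1}$ be a convex body, and set $P := \{(tx, t) : x \in \Omega,\ 0 \leq t \leq 1\}$. Then for all $s, N > 0$,
\[ v_{\Omega \times [0,N]}(s) \asymp \int_0^N v_\Omega\Big(\frac st\Big) \dint t \qquad \text{and} \qquad v_P(s) \asymp \int_0^1 t^{n-1}\, v_\Omega\Big(\frac{s}{t^n(1-t)}\Big) \dint t. \]
\end{lem}

\begin{proof}
By Lemmata \ref{depth}(iii) and \ref{regular}(i), the function $v$ of any convex body changes only by a bounded factor if the depth is replaced by a function comparable to the volume of the Macbeath region. Let $x \in \inte \Omega$, and let $B_x$ be formed with respect to $\Omega$. The Macbeath region of $(x,u)$ in $\Omega \times [0,N]$ has volume $2\min\{u, N-u\}\, m(B_x)$. This gives the first formula.

Now let $0 < t < 1$. The two points $(tx, t) \pm (z + \tau x, \tau)$ lie in $P$ if and only if
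\[ |\tau| \leq \min\{t, 1-t\} \qquad \text{and} \qquad \pm z \in (t \pm \tau)(\Omega - x). \]
These conditions imply $z \in 2tB_x$, and they hold if $|\tau| \leq \frac12\min\{t, 1-t\}$ and $z \in \frac t2 B_x$. So the Macbeath region of $(tx,t)$ in $P$ has volume $\asymp t^n(1-t)\, m(B_x)$, and the second formula follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{toral}]
Set $n := d + 1$, $K := \Omega \times [0,N]$, and $\Lambda := \{(l + j\alpha, j) : l \in L,\ j \in \Z\}$. If $u$ is uniformly distributed in $(0,1)$ and independent of $(L, \alpha, y)$, then $\Gamma := \Lambda + (y,u)$ is a uniform translate of $\Lambda$, and $\Delta(K, \Gamma) = D_N$. We have
\[ \Lambda^* = \{(w, \tau) : w \in L^*,\ \tau + w \cdot \alpha \in \Z\} \qquad \text{and} \qquad \FK(w,\tau) = \widehat{\one_\Omega}(w) \int_0^N e(-\tau t) \dint t. \]
The function $\FK$ vanishes at those nonzero points of $\Lambda^*$ for which $w = 0$. Given $L$ and $w \in L^*_{\neq 0}$, the number $w \cdot \alpha$ is uniformly distributed modulo one. Averaging first over $\alpha$ and then applying Theorem \ref{SR}(i) to $L^*$, we see that $(\Lambda, K)$ is of Siegel type.

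Now let $s > m(\Omega)$ and $E := \{|\FK| > s\}$. Since $|\FK(w,\tau)| \leq m(\Omega)/(\pi|\tau|)$, the bounded set $E$ lies in $\R^d \times (-\frac12, \frac12)$. Let $\phi(w) \in [0,1]$ be the length of $\{\tau : (w,\tau) \in E\}$, and let $S$ be the sum of $\phi$ over the primitive points of $L^*$. Let $Z$ be the number of $(w,\tau) \in \Lambda^* \cap E$ for which $w$ is primitive in $L^*$. Given $L$, the variable $Z$ is a sum of indicators, one for each primitive $w$, with means $\phi(w)$. Primitive points $w' \neq \pm w$ are linearly independent of $w$, so the corresponding two indicators are independent. Thus
\[ \EE[Z \mid L] = S \qquad \text{and} \qquad \EE[Z^2 \mid L] \leq S^2 + 2S. \]
By Theorem \ref{SR}(ii) and Remark \ref{layer}, we obtain $\EE Z = m(E)/\zeta(d)$ and $\EE Z^2 \ll m(E)^2 + m(E)$. As in \eqref{secondmoment}, it follows that $(\Lambda, K)$ is of $\big(m(\Omega), c\big)$-Rogers type for some $c = c(d)$. Theorem \ref{general} and Lemma \ref{cylcone} now give \eqref{toraltail}.

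If $\as(\Omega) > 0$, then $v_\Omega(t) \asymp_\Omega \min\{1, t\}^{2/(d+1)}$ by Theorem \ref{wetfacts}(i). Since $2/(d+1) < 1$, the integral in \eqref{toraltail} is then $\asymp_\Omega N(s/N)^{2/(d+1)}$. If $\Omega$ is a polytope, we instead apply \eqref{affine} and Theorem \ref{wetfacts}(ii) to the polytope $\Omega \times [0,1]$. This gives the two explicit formulas.
\end{proof}

\begin{standing}
In the rest of the paper, $\Lambda$ is a Haar lattice in $\R^n$, and one of the following holds.
\begin{itemize}
\item The set $\Gamma$ is a uniform translate of $\Lambda$.
\item We have $\Gamma = \Lambda$ and $n \geq 3$.
\end{itemize}
For a bounded Borel function $\phi$ of bounded support, we write $\cS\phi := \sum_{z \in \Gamma,\, z \neq 0} \phi(z) - \int \phi \dint m$.
\end{standing}

Note that $|\Delta(K) - \cS\one_K| \leq 1$. The Poisson summation formula gives
\begin{equation}\label{smoothpart}
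|\cS\phi| \leq |\phi(0)| + \sum_{w \in \Lambda^*_{\neq 0}} |\widehat\phi(w)| \qquad \text{if } \phi \text{ is smooth}.
\end{equation}
We also have
\begin{equation}\label{roughpart}
\EE|\cS\phi|^2 \ll \int \phi \dint m \qquad \text{if } 0 \leq \phi \leq 1.
\end{equation}
For a Haar lattice, \eqref{roughpart} is contained in Remark \ref{layer}. For a Haar grid, the left-hand side equals $\int \phi^2 \dint m$ by Parseval's identity, Theorem \ref{SR}(i), and Plancherel's theorem. We can now justify Remark \ref{linear}.

\begin{thm}\label{latticeupper}
For every convex body $K$ with $m(K) \geq 1$ and every $s > 0$, we have $\PP\big(|\Delta(K)| > s\big) \ll v_K(s)/s^2$.
\end{thm}

\begin{proof}
If $s \leq 4$, then $v_K(s)/s^2 \gg 1$ by Remark \ref{sigma}, and there is nothing to prove. Let $s > 4$, and let $f$ and $g$ be as in Lemma \ref{split}. By \eqref{smoothpart}, the inequality $|\Delta(K)| > s$ implies
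\[ \sum_{w \in \Lambda^*_{\neq 0}} |\widehat f(w)| > \frac s4 \qquad \text{or} \qquad |\cS g| > \frac s4. \]
In the first case, $\sum |\widehat f(w)|^{1/2} > s^{1/2}/2$. By Markov's inequality and Theorem \ref{SR}(i), this has probability $\ll s^{-1/2}\int |\widehat f|^{1/2} \dint m \ll v_K(s)/s^2$. By \eqref{roughpart}, the second case has probability $\ll v_K(s)/s^2$ as well.
\end{proof}

Our last application requires a maximal inequality.

\begin{lem}\label{maximal}
Let $K$ be a convex body of volume $V \geq 2$, and let $\ell$ be a nonconstant affine function on $\R^n$. Then
\[ \EE \sup_{t \in \R} \big|\Delta\big(K \cap \{\ell \leq t\}\big)\big| \ll \sigma(K) \log^2 V. \]
\end{lem}

\begin{proof}
We may assume that $\ell(K) = [0,1]$ and that $t \in [0,1]$. Set $J := \lceil V \rceil$. For $0 \leq j \leq J + 2$, let $\rho_j$ be the even $2$-periodic function on $\R$ with
\[ \rho_j(u) = \min\big\{1, \max\{0, j - Ju\}\big\} \qquad \text{for } u \in [0,1], \]
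and put $r_j := \rho_j \circ \ell$. Then $0 = r_0 \leq r_1 \leq \dots \leq r_{J+2} \leq 1$. If $j = \lfloor Jt \rfloor$, then $r_j \leq \one_{\{\ell \leq t\}} \leq r_{j+2}$ on $K$. The difference $r_{j+2} - r_j$ vanishes on $K$ unless $(j-1)/J \leq \ell \leq (j+2)/J$. By convexity, the part of $K$ on which these inequalities hold has volume at most $3nV/J \leq 3n$. Hence
\begin{equation}\label{discretize}
\sup_t \big|\Delta\big(K \cap \{\ell \leq t\}\big)\big| \leq \max_j |\cS(r_j f)| + \max_j |\cS(r_j g)| + 3n + 1,
\end{equation}
where $f$ and $g$ are given by Lemma \ref{split} with $s = \sigma := \sigma(K)$. By Remark \ref{sigma}, we have $\sigma \gg 1$ and
\[ \int g \dint m \ll \sigma^2, \qquad \int |\widehat f| \dint m \ll \sigma \log V. \]

Over one period, $\rho_j$ has total variation $O(1)$ and $\rho_j'$ has total variation $O(J)$. So we may write $r_j(x) = \sum_{k \in \Z} c_{j,k}\, e(k\theta \cdot x)$, where $\theta := \frac12\nabla\ell$ and
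\[ |c_{j,k}| \ll \gamma_k := \min\left\{\frac1{1 + |k|}, \frac{J}{1 + k^2}\right\}. \]
Applying \eqref{smoothpart} to each term, we obtain
\[ \max_j |\cS(r_j f)| \ll \sum_{k \in \Z} \gamma_k \bigg(1 + \sum_{w \in \Lambda^*_{\neq 0}} |\widehat f(w - k\theta)|\bigg). \]
Since $\sum_k \gamma_k \ll \log V$, Theorem \ref{SR}(i) shows that the right-hand side has mean $\ll \sigma\log^2 V$.

For the remaining term, we use the Rademacher--Menshov argument. Let $\mathcal I$ be the family of pairs $(a,a') = \big(i2^k, (i+1)2^k\big)$ with integers $i, k \geq 0$ and $a' \leq J + 2$. Each $r_j$ is a sum of $O(\log V)$ differences $r_{a'} - r_a$ with distinct $(a,a') \in \mathcal I$. For fixed $k$, the sum of all these differences is at most $1$. By the Cauchy--Schwarz inequality and \eqref{roughpart},
\[ \EE \max_j |\cS(r_j g)|^2 \ll \log V \sum_{(a,a') \in \mathcal I} \int (r_{a'} - r_a)\, g \dint m \ll \sigma^2 \log^2 V. \]
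Substituting these two estimates into \eqref{discretize} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{almostsure}]
Since $C$ is convex, is unbounded, and has nonempty interior, we have $m(C_R) \to \infty$. Convexity also gives $m(C_R) \ll_{C,\ell} R^n$ for $R \geq 1$.

(i) Apply Lemma \ref{maximal} to $K = C_{2^j}$ for large $j$. By Markov's inequality and the Borel--Cantelli lemma, almost surely
\[ \sup_{R \leq 2^j} |\Delta(C_R)| \leq j^4\, \sigma(C_{2^j}) \]
for all sufficiently large $j$. Given a large $R$, use this bound with $2^{j-1} < R \leq 2^j$.

(ii) Let $\beta < \beta(C)$, and choose $R_k \to \infty$ with $\sigma(C_{R_k})/R_k^\beta \to \infty$. By \eqref{typical}, the events $|\Delta(C_{R_k})| > \kappa\, \sigma(C_{R_k})$ have probability $\gg 1$ for all large $k$. With probability $\gg 1$, therefore, infinitely many of them occur, and then $\Delta(C_R)$ is not $O(R^\beta)$.

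(iii) In suitable coordinates we have $C_R = RP$, with $P$ as in Lemma \ref{cylcone}. Theorem \ref{wetfacts}(i) gives $v_\Omega(u) \asymp_\Omega \min\{1,u\}^{2/n}$. The integral $\int_0^1 t^{n-3}(1-t)^{-2/n} \dint t$ converges because $n \geq 3$, so Lemma \ref{cylcone} yields $v_P(s) \asymp_\Omega s^{2/n}$ for $0 < s \leq 1$. By \eqref{affine} and Remark \ref{sigma}, for large $R$ we obtain
\[ \sigma(RP)^2 \asymp v_{RP}\big(\sigma(RP)\big) \asymp_\Omega R^{n-2}\, \sigma(RP)^{2/n}. \]
Thus $\sigma(C_R) \asymp_\Omega R^{n(n-2)/(2(n-1))}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ba} I.~B\'ar\'any, \textit{Random polytopes, convex bodies, and approximation}, in: Stochastic Geometry, Lecture Notes in Math.\ \textbf{1892}, Springer, 2007, 77--118.

\bibitem{BL} I.~B\'ar\'any and D.~G.~Larman, \textit{Convex bodies, economic cap coverings, random polytopes}, Mathematika \textbf{35} (1988), 274--291.

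\bibitem{BM} I.~B\'ar\'any and J.~Matou\v{s}ek, \textit{The randomized integer convex hull}, Discrete Comput.\ Geom.\ \textbf{33} (2005), 3--25.

\bibitem{Be} T.~Beretti, \textit{The Fourier transform of planar convex bodies and discrepancy over intervals of rotations}, arXiv:2408.15412.

\bibitem{BCT} L.~Brandolini, L.~Colzani, and G.~Travaglini, \textit{Irregularities of distribution and Fourier transforms of multi-dimensional convex bodies}, arXiv:2503.00973.

\bibitem{BHI} L.~Brandolini, S.~Hofmann, and A.~Iosevich, \textit{Sharp rate of average decay of the Fourier transform of a bounded set}, Geom.\ Funct.\ Anal.\ \textbf{13} (2003), 671--680.

\bibitem{BT} L.~Brandolini and G.~Travaglini, \textit{Irregularities of distribution and geometry of planar convex sets}, arXiv:2104.12017.

\bibitem{BC} S.~Brazitikos and G.~Chasapis, \textit{Sharp estimates for the Cram\'er transform of log-concave measures and geometric applications}, arXiv:2405.07253.

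\bibitem{BNW} J.~Bruna, A.~Nagel, and S.~Wainger, \textit{Convex hypersurfaces and Fourier transforms}, Ann.\ of Math.\ \textbf{127} (1988), 333--365.

\bibitem{BE} S.~Bubeck and R.~Eldan, \textit{The entropic barrier: a simple and optimal universal self-concordant barrier}, arXiv:1412.1587.

\bibitem{DF1} D.~Dolgopyat and B.~Fayad, \textit{Deviations of ergodic sums for toral translations I. Convex bodies}, Geom.\ Funct.\ Anal.\ \textbf{24} (2014), 85--115.

\bibitem{DF2} D.~Dolgopyat and B.~Fayad, \textit{Deviations of ergodic sums for toral translations II. Boxes}, Publ.\ Math.\ Inst.\ Hautes \'Etudes Sci.\ \textbf{132} (2020), 293--352.

\bibitem{DF3} D.~Dolgopyat and B.~Fayad, \textit{Limit theorems for toral translations}, Proc.\ Sympos.\ Pure Math.\ \textbf{89} (2015), 227--277; arXiv:2006.11748.

\bibitem{ELR} G.~Ewald, D.~G.~Larman, and C.~A.~Rogers, \textit{The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space}, Mathematika \textbf{17} (1970), 1--20.

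\bibitem{GP} A.~Giannopoulos and M.~Pafis, \textit{Wet-part doubling for log-concave probability measures}, arXiv:2611.29020.

\bibitem{Go} F.~G\"otze, \textit{Lattice point problems and the central limit theorem in Euclidean spaces}, Doc.\ Math., Extra Vol.\ ICM III (1998), 245--255.

\bibitem{Ho} S.~Holmin, \textit{The number of points from a random lattice that lie inside a ball}, arXiv:1311.2865.

\bibitem{Kel} D.~Kelmer, \textit{On the mean square of the remainder for the Euclidean lattice point counting problem}, arXiv:1512.06012.

\bibitem{Ken} D.~G.~Kendall, \textit{On the number of lattice points inside a random oval}, Quart.\ J.\ Math.\ Oxford \textbf{19} (1948), 1--26.

\bibitem{Kl} B.~Klartag, \textit{On convex perturbations with a bounded isotropic constant}, Geom.\ Funct.\ Anal.\ \textbf{16} (2006), 1274--1290.

\bibitem{KS} D.~Kleinbock and M.~Skenderi, \textit{Inhomogeneous Diophantine approximation for generic homogeneous functions}, arXiv preprint, 2022.

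\bibitem{LV} L.~Lov\'asz and S.~Vempala, \textit{The geometry of logconcave functions and sampling algorithms}, Random Structures Algorithms \textbf{30} (2007), 307--358.

\bibitem{Po} A.~N.~Podkorytov, \textit{The asymptotic of a Fourier transform on a convex curve}, Vestnik Leningrad Univ.\ Math.\ \textbf{24} (1991), 57--65.

\bibitem{Ro} C.~A.~Rogers, \textit{Mean values over the space of lattices}, Acta Math.\ \textbf{94} (1955), 249--287.

\bibitem{Schl} S.~Schlie, \textit{On the randomized lattice-point count problem}, arXiv:2611.16769.

\bibitem{Schm} W.~M.~Schmidt, \textit{A metrical theorem in geometry of numbers}, Trans.\ Amer.\ Math.\ Soc.\ \textbf{95} (1960), 516--529.

\bibitem{SW} C.~Sch\"utt and E.~Werner, \textit{The convex floating body}, Math.\ Scand.\ \textbf{66} (1990), 275--290.

\bibitem{Si} C.~L.~Siegel, \textit{A mean value theorem in geometry of numbers}, Ann.\ of Math.\ \textbf{46} (1945), 340--347.

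\bibitem{Sk} M.~M.~Skriganov, \textit{Ergodic theory on $\operatorname{SL}(n)$, Diophantine approximations and anomalies in the lattice point problem}, Invent.\ Math.\ \textbf{132} (1998), 1--72.

\bibitem{Tr} J.~Trevisan, \textit{Lattice counting problem}, arXiv:2105.05174.

\end{thebibliography}

\end{document}
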